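\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\newtheorem{egs}[thm]{Examples}
\newtheorem{warn}[thm]{Warning}
\newtheorem{con}[thm]{Construction}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\lS}{\mathbb S}
\newcommand{\lZ}{\mathbb Z}
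\newcommand{\lF}{\mathbb F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\op}{^{\mathrm{op}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\fp}{mod}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator*{\colim}{colim}

\title[Canonical models for triangulated categories]{Canonical models for triangulated categories with square-zero dual}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a condition under which an ordinary category determines both its triangulation and a stable $\infty$-category enhancing it. The category is assumed to be Hom-finite over a complete local ring, and the condition is that the dual of its Hom-bimodule has vanishing tensor square. Such a category has essentially at most one pretriangulation. If it has one, then it has a unique model, every functor out of it which admits both adjoints lifts uniquely to models, and so does every natural transformation between such functors. The condition holds for perfect modules over every proper algebra over the $p$-complete sphere, and over the $p$-completions of $MU$ and $BP$.

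These results follow from a vanishing theorem for the cohomology of stable $\infty$-categories and of abelian categories with bimodule coefficients.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

A stable homotopy theory can be looked at on three levels. There is a model, say a stable $\infty$-category $\cC$ or its stable derivator. There is the triangulated category $\Ho(\cC)$. And there is the ordinary category underlying the latter. The passage from the first level to the second one is well understood. Working with derivators, Groth \cite{Gro16} shows that it is $2$-functorial: exact morphisms, among them all adjoints, acquire canonical exact structures, and every natural transformation respects these. As a consequence, the triangulation is independent of the choices made in its construction. It is thus canonical once a model has been fixed.

Each step in the opposite direction fails in general. A triangulated category need not have a model \cite{MSS}, and it can have inequivalent ones \cite{Schl}; see also \cite{DM} for exotic pretriangulated categories. An exact functor need not come from a functor of models, even if it has both adjoints \cite{RVN}, and if it does, the lift need not be unique \cite{CS}.

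In this paper we show that one elementary condition on the underlying ordinary category removes all of these phenomena. Let $k$ be a complete Noetherian local ring, for example $\lZ_p$ or a field, and let $(-)^\vee$ denote Matlis duality. Let $\cT$ be a $k$-linear additive category with finitely generated morphism modules. We say that $\cT$ has \emph{square-zero dual} if
\begin{equation}\label{eq:intro}
\cT(A,-)^\vee\otimes_\cT\cT(-,C)^\vee=0\qquad\text{for all }A,C\in\cT.
\end{equation}
By a pretriangulation we mean a triangulation without the octahedral axiom. Ordinary categories and functors are understood to be Hom-finite and $k$-linear, respectively. For $k=\lZ_p$ this involves no additional structure.

\begin{thm*}
Let $\cT$ be a pretriangulated category with square-zero dual.
\begin{enumerate}
\item Every functor from $\cT$ to a pretriangulated category which has both adjoints carries a unique exact structure. In particular, the suspension and the triangles of $\cT$ are determined by the category $\cT$ up to unique isomorphism.
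\item There is a stable $\infty$-category $\cC$ with an exact equivalence $\Ho(\cC)\simeq\cT$. In particular, the octahedral axiom holds in $\cT$.
\item For a stable $\infty$-category $\cD$, every functor $\Ho(\cC)\to\Ho(\cD)$ which has both adjoints lifts to an exact functor $\cC\to\cD$. Natural transformations between such functors lift uniquely up to homotopy. In particular, $\cC$ is unique up to equivalence.
\end{enumerate}
\end{thm*}

The three parts are Theorems~\ref{thm:exact}, \ref{thm:model}, and~\ref{thm:lift}. Together they say that, on this class of stable $\infty$-categories, the passage to the bare homotopy category is a biequivalence onto an explicitly described $2$-category of ordinary categories (Theorem~\ref{thm:main}).

For $p$-complete finite spectra, condition \eqref{eq:intro} amounts to the known relation $I\wedge I=0$ for the Brown--Comenetz dual of the sphere \cite{HP}. This goes back to the theorem of Margolis and Lin that there are no essential maps from $H\lF_p$ to finite spectra \cite{Mar,Lin}. For a general ring spectrum, a sufficient condition can be read off from the underlying spectrum alone (Proposition~\ref{prop:criterion}). After $p$-completion it holds for \emph{every} ring spectrum whose underlying spectrum is finite, for spherical group rings of loop spaces of simply connected spaces of finite type, and for $MU$ and $BP$. The module theory of each of these ring spectra is therefore determined by its homotopy category, with the triangulation forgotten. Moreover, the self-equivalences of the category of perfect modules are given by the invertible bimodules, and its graded center is topological Hochschild cohomology. There are also algebraic examples, as every proper dg algebra acquires the property after adjoining infinitely many variables (Example~\ref{eg:poly}).

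The closest earlier results are of three kinds. Schwede \cite{Sch} proves that a stable model category whose homotopy category is triangulated equivalent to the stable homotopy category is Quillen equivalent to spectra, and Patchkoria \cite{Pat} proves a $2$-local equivariant version. These arguments use specific information about stable stems, and they do not lift the given equivalence. In algebra and geometry, uniqueness and lifting theorems are obtained from $t$-structures and ample families of objects \cite{LO,Ant,CNS}. Finally, Muro \cite{Mur22} proves existence and uniqueness of enhancements for finite categories over a perfect field which satisfy a bimodule periodicity condition. The uniqueness statements in these works compare categories which are assumed to have models, and their lifting statements start from functors which are assumed to be exact. Here the existence of a model and the exactness are both conclusions.

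Our proofs use two established ideas. One is Heller's description of pretriangulations by natural classes in $\Ext^3$ \cite{Hel}, together with Muro's study of the problem of lifting these to Hochschild classes \cite{Mur20}. The other is obstruction theory along Postnikov towers \cite{DKS}, in the form using product-preserving presheaves which is familiar from \cite{PV,PP}. The new ingredient is a vanishing theorem which shows that all the obstruction groups are zero (Theorem~\ref{thm:vanishing}). Every homology class of a category with finite colimits is supported on a cubical diagram. An $(n+1)$-cube is a morphism $X\to Z$ of $n$-cubes, and \eqref{eq:intro} yields a factorization $X\to Y\to Z$ such that the class is supported on $Y$ alone. After finitely many steps it is supported on a single object, and so it vanishes if it has positive degree.

The paper is organized as follows. In \S\ref{sec:dual} we discuss condition \eqref{eq:intro} and give examples, and in \S\ref{sec:exact} we construct exact structures. In \S\S\ref{sec:cohomology}--\ref{sec:vanishing} we recall cohomology with bimodule coefficients, study factorizations, and prove the vanishing theorem. We apply it in \S\ref{sec:lift} to lift functors and transformations and in \S\ref{sec:model} to construct models. In \S\ref{sec:main} we assemble the results and specialize them to ring spectra.

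\textbf{Prerequisites.} We use the basic theory of stable $\infty$-categories from \cite{HA}. Mapping spaces are denoted by $\Map$, mapping spectra by $\map$, and morphisms in homotopy categories by $[-,-]$. All gradings are homological. A \emph{model} of a pretriangulated category $\cT$ is a small stable $\infty$-category $\cC$ with an exact equivalence $\Ho(\cC)\simeq\cT$.

\section{Categories with square-zero dual}\label{sec:dual}

In this section we introduce our hypothesis, reformulate it in terms of elements, and verify it in examples.

Throughout, $k$ is a commutative complete Noetherian local ring with maximal ideal $\fm$. For a $k$-module $M$ we write $M^\vee$ for the module of $k$-linear maps from $M$ to the injective hull of $k/\fm$. The functor $(-)^\vee$ is exact and faithful, and $M\cong M^{\vee\vee}$ if $M$ is finitely generated.

A category is \textbf{Hom-finite} if it is essentially small, additive, and $k$-linear with finitely generated morphism modules. The categories called $\cT$ or $\cT'$ below are always Hom-finite, and functors between Hom-finite categories, including suspensions, are $k$-linear. We never ask for linear structures on $\infty$-categories. Every additive map between finitely generated $\lZ_p$-modules is linear. Hence for $k=\lZ_p$ Hom-finiteness is a property of the underlying category, and every functor with an adjoint is linear.

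For $A,C\in\cT$ we have the contravariant functor $L_A=\cT(A,-)^\vee$ and the covariant functor $V_C=\cT(-,C)^\vee$.

\begin{defn}
The category $\cT$ has \textbf{square-zero dual} if $L_A\otimes_\cT V_C=0$ for all $A,C\in\cT$.
\end{defn}

\begin{defn}
Let $L$ be a contravariant and $V$ a covariant additive functor from an additive category to $k$-modules. The pair $(L,V)$ is \textbf{disjoint} if for every object $W$ and all $u\in L(W)$, $v\in V(W)$ there is a morphism $e\colon W'\to W$ with $L(e)u=0$ and $v\in\im V(e)$.
\end{defn}

\begin{lem}\label{lem:elements}
The following are equivalent for objects $A,C$ of a pretriangulated category $\cT$.
\begin{enumerate}
\item The tensor product $L_A\otimes_\cT V_C$ vanishes.
\item For all $W$ and all $u\in L_A(W)$, $v\in V_C(W)$ there is a morphism $f\colon W\to Y$ with $u\in\im L_A(f)$ and $V_C(f)v=0$.
\item The pair $(L_A,V_C)$ is disjoint.
\end{enumerate}
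\end{lem}
\begin{proof}
Since $L_A$ is cohomological, its category of elements $(W,u)$ is filtered, and the tensor product is $\colim_{(W,u)}V_C(W)$. This shows that (i) and (ii) are equivalent. For the equivalence of (ii) and (iii), apply $L_A$ and $V_C$ to a distinguished triangle starting with $W'\to W\to Y$.
\end{proof}

\begin{prop}\label{prop:criterion}
Let $R$ be a ring spectrum which is bounded below, whose homotopy groups are finitely generated $\lZ_p$-modules, and such that $\map(H\lF_p,R)=0$. Then $\Ho(\Perf R)$ is Hom-finite over $\lZ_p$ and has square-zero dual.
\end{prop}
\begin{proof}
Mapping spectra between perfect modules lie in the thick subcategory of $\Sp$ generated by $R$, and so they inherit the three properties. We verify Lemma~\ref{lem:elements}(ii). Choose $n$ with $p^nu=0$ and $r\geq0$ such that $\map(A,W)$ is $(-r)$-connective. Write $\tau_{\leq r}\lS$ as the colimit of a sequence of finite spectra starting with $\lS$. Smashing with $\lS/p^n$ gives a sequence of finite spectra $K_m$ with colimit $K=\tau_{\leq r}\lS\otimes\lS/p^n$. Let $f_m\colon W\to W\otimes K_m$ be the maps induced by the bottom cell.

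The map
\[
[A,W]/p^n\to\pi_0(\map(A,W)\otimes\lS/p^n)\cong\pi_0(\map(A,W)\otimes K)
\]
is injective. Hence $u$ vanishes on the kernel of $[A,f_m]$, which is to say that $u\in\im L_A(f_m)$ for all $m$. The spectrum $K$ is a finite extension of shifts of $H\lF_p$, so that $[K,\map(W,C)]=0$. By the Milnor sequence, $\lim_m[W\otimes K_m,C]=0$. This limit is the dual of $\colim_mV_C(W\otimes K_m)$, and therefore $V_C(f_m)v=0$ for large $m$.
\end{proof}

\begin{egs}\label{egs:rings}
There are no essential maps from shifts of $H\lF_p$ to harmonic spectra, and $p$-locally the finite spectra, $MU$, and $BP$ are harmonic \cite[\S4]{Rav}, as are all suspension spectra \cite{HR}. Neither $p$-localization nor $p$-completion changes $\map(H\lF_p,-)$. The proposition thus applies to the $p$-completions of the following ring spectra.
\begin{enumerate}
\item Every ring spectrum whose underlying spectrum is finite. This includes $\lS$, the duals $D(X_+)$ of finite complexes, the spherical group rings of compact Lie groups, and the spherical category algebras of finite categories.
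\item The spectra $\Sigma^\infty_+\Omega X$ for simply connected spaces $X$ of finite type.
\item The spectra $MU$ and $BP$, with any associative multiplication.
\item The endomorphism ring spectrum of $\bigoplus_{H\leq G}\Sigma^\infty G/H_+$ in genuine $G$-spectra, for a finite group $G$. By the tom Dieck splitting its underlying spectrum is a finite sum of suspension spectra of classifying spaces of finite groups.
\end{enumerate}
It also applies to every proper $\lS^\wedge_p$-algebra, that is, to every algebra which is perfect as an $\lS^\wedge_p$-module.
\end{egs}

\begin{eg}\label{eg:poly}
Let $k$ be a field and let $R_0$ be a dg algebra whose homology is bounded below and degreewise finite-dimensional. Put $R=R_0\otimes_kk[x_1,x_2,\ldots]$ with $|x_i|=2i$. Then $\Ho(\Perf R)$ has square-zero dual. Indeed, any two perfect modules $W,C$ are extended from some $R_0[x_1,\ldots,x_m]$, so that $x_i$ acts injectively on $\pi_\ast\map(W,C)$ for $i>m$. For the map $f\colon W\to W/x_i$ to the cone of $x_i$ this gives $V_C(f)=0$. For large $i$ we also have $[A,\Sigma^{2i}W]=0$, and then $L_A(f)$ is surjective.
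\end{eg}

\begin{warn}
A non-zero category with a Serre functor $S$ never has square-zero dual, since $L_A\otimes_\cT V_{SA}\cong\cT(SA,SA)^\vee$. The counterexamples in \cite{MSS,Schl,RVN,CS} all involve categories with Serre functors.
\end{warn}

\section{Automatic exactness}\label{sec:exact}

In this section $\cT$ is a pretriangulated category with square-zero dual. We show that exact structures on functors out of $\cT$ exist and are unique. No models are involved.

A functor is \textbf{adjointable} if it has a left adjoint and a right adjoint. Given adjointable functors $S',S\colon\cT\to\cT'$ and morphisms $x\colon X_1\to X_2$ and $f\colon X_2\to Y$, we consider the submodule
\[
U(x,f)=\{c\mid Sf\circ c=0\}+\cT'(S'Y,SX_2)\circ S'(fx)\ \subseteq\ \cT'(S'X_1,SX_2),
\]
and we write $U(f)=U(\id,f)$.

\begin{lem}\label{lem:small}
For every $x$ and $n$ there is an $f$ with $U(x,f)\subseteq\fm^n\cT'(S'X_1,SX_2)$.
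\end{lem}
\begin{proof}
Put $H=\cT'(S'X_1,SX_2)$ and choose generators $v_1,\ldots,v_r$ of the finite length module $(H/\fm^nH)^\vee\subseteq H^\vee$. By adjunction, $L=\cT'(S'X_1,S-)^\vee$ is of the form $L_A$ and $V=\cT'(S'-,SX_2)^\vee$ is of the form $V_C$. We have $v_i\in L(X_2)=V(X_1)$. Lemma~\ref{lem:elements}(ii) for $A^r$ and $C^r$ gives a morphism $f\colon X_2\to Y$ such that $v_i\in\im L(f)$ and $V(fx)v_i=0$ for all $i$. These two relations imply that $v_i$ vanishes on the two summands of $U(x,f)$. The common kernel of the $v_i$ is $\fm^nH$.
\end{proof}

\begin{defn}
A \textbf{cone system} for a functor $G\colon\cT\to\cT'$ consists of an adjointable functor $S\colon\cT\to\cT'$ and, for every $f\colon X\to Y$ in $\cT$, a sequence
\[
GX\xrightarrow{Gf}GY\xrightarrow{g_f}C_f\xrightarrow{h_f}SX\xrightarrow{Sf}SY
\]
which is sent to an exact sequence by all representable and corepresentable functors. We require that for every commutative square $yf_1=f_2x$ in $\cT$ there is a morphism $z\colon C_{f_1}\to C_{f_2}$ with $zg_{f_1}=g_{f_2}\circ Gy$ and $h_{f_2}z=Sx\circ h_{f_1}$.
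\end{defn}

Let $(S',C',g',h')$ and $(S,C,g,h)$ be two cone systems for $G$. We say that $c\colon S'X\to SX$ is \textbf{adapted} to $f\colon X\to Y$ if there is a morphism $b\colon C'_f\to C_f$ with $bg'_f=g_f$ and $h_fb=ch'_f$.

\begin{prop}\label{prop:adapted}
For every $X$ there is a unique morphism $\psi_X\colon S'X\to SX$ which is adapted to all morphisms with source $X$. These morphisms form a natural isomorphism, and every $b$ which witnesses that $\psi_X$ is adapted is invertible.
\end{prop}
\begin{proof}
For a single $f$, exactness of the sequences yields first $b$ and then an adapted $c$. If $c$ is adapted to $f$, then so is $c+h_fe+e'\circ S'f$ for any $e,e'$, with witness $b+eh'_f$. Thus all elements of $c+U(f)$ are adapted to $f$.

Let $yf_1=f_2x$ with $f_i\colon X_i\to Y_i$, let $z',z$ be as in the definition, and let $c_i$ be adapted to $f_i$ with witness $b_i$. The morphism $b_2z'-zb_1$ annihilates $g'_{f_1}$ and is hence of the form $eh'_{f_1}$. It follows that $(c_2\circ S'x-Sx\circ c_1-h_{f_2}e)h'_{f_1}=0$, so that
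\begin{equation}\label{eq:chase}
c_2\circ S'x-Sx\circ c_1\ \in\ h_{f_2}\circ\cT'(S'X_1,C_{f_2})+\cT'(S'Y_1,SX_2)\circ S'f_1.
\end{equation}
Taking identities for $x$ and $y$, we see that the morphisms adapted to $f$ form exactly one coset of $U(f)$. If $f_1$ and $f_2$ have the same source $X$, then we apply \eqref{eq:chase} to the two projections from $(f_1,f_2)\colon X\to Y_1\oplus Y_2$ to $f_1$ and $f_2$. Subtracting the results gives
\begin{equation}\label{eq:two}
c_1-c_2\in U(f_1)+U(f_2).
\end{equation}

Put $H=\cT'(S'X,SX)$. By Lemma~\ref{lem:small} there are morphisms $f_n$ with source $X$ and $U(f_n)\subseteq\fm^nH$. This proves uniqueness. Choose $c_n$ adapted to $f_n$. By \eqref{eq:two} the $c_n$ form a Cauchy sequence, and we let $\psi_X$ be its limit. If $c$ is adapted to some $f$, then \eqref{eq:two} shows that $\psi_X-c$ lies in $\bigcap_n(U(f)+\fm^nH)=U(f)$. Hence $\psi_X$ is adapted to $f$.

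For $x\colon X_1\to X_2$ we apply \eqref{eq:chase} with $f_2=f$, $f_1=fx$, and $y=\id$. It shows that $\psi_{X_2}\circ S'x-Sx\circ\psi_{X_1}$ lies in $U(x,f)$ for all $f$, and so it vanishes by Lemma~\ref{lem:small}. Exchanging the two systems gives a transformation $S\to S'$. Both composites are adapted to all morphisms, hence they are identities by uniqueness. The statement about $b$ follows from the five lemma and the Yoneda lemma.
\end{proof}

\begin{thm}\label{thm:exact}
Let $\cT,\cT'$ be pretriangulated and let $\cT$ have square-zero dual. Every adjointable functor $G\colon\cT\to\cT'$ has a unique exact structure $G\Sigma\cong\Sigma G$. Every natural transformation between two such functors is exact.
\end{thm}
\begin{proof}
Distinguished triangles on the morphisms $Gf$ define a cone system with $S'=\Sigma G$. Since $G$ is adjointable, the images of distinguished triangles in $\cT$ define a second one with $S=G\Sigma$. By Proposition~\ref{prop:adapted}, $\psi^{-1}$ is an exact structure. Conversely, the components of the inverse of any exact structure are adapted to all morphisms by the axiom on morphisms of triangles, and so this inverse is $\psi$.

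Given $\alpha\colon G_1\to G_2$, we transport the exact structure of $G_1\oplus G_2$ along the automorphism $\left(\begin{smallmatrix}1&0\\ \alpha&1\end{smallmatrix}\right)$. By uniqueness the structure is unchanged, and this says that $\alpha$ is exact.
\end{proof}

\begin{cor}\label{cor:unique}
For two pretriangulations $(\Sigma,\Delta)$ and $(\Sigma',\Delta')$ on a category with square-zero dual there is a unique isomorphism $\Sigma\cong\Sigma'$ which takes $\Delta$ to $\Delta'$.
\end{cor}
\begin{proof}
Apply Theorem~\ref{thm:exact} to the identity functor.
\end{proof}

\section{Cohomology with bimodule coefficients}\label{sec:cohomology}

In this short section we fix notation for ends and record two standard facts.

Let $\cJ$ be a small $\infty$-category with twisted arrow category $\Tw(\cJ)\to\cJ\op\times\cJ$. For $E\colon\cJ\op\times\cJ\to\Sp$ we write $\int_\cJ E=\lim_{\Tw(\cJ)}E$. For functors $F,F'$ from $\cJ$ to a stable $\infty$-category there is a natural equivalence
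\begin{equation}\label{eq:end}
\map(F,F')\simeq\textstyle\int_\cJ\map(F-,F'-);
\end{equation}
see \cite[\S5]{GHN}. A \textbf{bimodule} is a functor $B$ from $\cJ\op\times\cJ$ to abelian groups. Its \textbf{cohomology} is $H^s(\cJ;B)=\pi_{-s}\int_\cJ B$. This vanishes for $s<0$, and $H^0$ is the group of natural families of elements of the groups $B(x,x)$. For ordinary categories we recover the cohomology of Baues and Wirsching \cite{BW}. Although $B$ only depends on $\Ho(\cJ)$, its cohomology depends on $\cJ$.

Dually, for a functor $N$ from $\cJ\times\cJ\op$ to $k$-modules we form the colimit
\[
C(\cJ;N)=\colim_{\Tw(\cJ)\op}N
\]
in the derived $\infty$-category $D(k)$ and denote its homology by $H_s(\cJ;N)$. Then
\begin{equation}\label{eq:duality}
H^s(\cJ;N^\vee)\cong H_s(\cJ;N)^\vee.
\end{equation}
Restrictions of coefficients along functors are suppressed from the notation.

\begin{lem}\label{lem:edge}
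For $E\colon\cJ\op\times\cJ\to\Sp$ consider the map $\pi_0\int_\cJ E\to H^0(\cJ;\pi_0E)$.
\begin{enumerate}
\item If $H^{t+1}(\cJ;\pi_tE)=0$ for all $t\geq1$, then it is surjective.
\item If $H^s(\cJ;\pi_tE)=0$ for all $s\geq1$ and $t\geq0$, then it is bijective.
\end{enumerate}
\end{lem}
\begin{proof}
We may replace $E$ by its connective cover. Then $\int E$ is the limit of the tower $\int\tau_{\leq t}E$, whose layers have homotopy groups $\pi_i=H^{t-i}(\cJ;\pi_tE)$. In case (i) the maps in the tower are surjective on $\pi_0$. In case (ii) the $t$-th layer is concentrated in degree $t$. Both claims now follow from the Milnor sequence.
\end{proof}

\begin{lem}\label{lem:cubes}
Let $\cC$ be a small $\infty$-category with finite colimits. Every class in $H_s(\cC;N)$ lies in the image of $H_s([1]^n;N)$ for some diagram $[1]^n\to\cC$.
\end{lem}
\begin{proof}
Every small $\infty$-category is a localization of a poset \cite{BK}, \cite[\S6.3.7]{Ker}. Let $\ell\colon P\to\cC$ be such a localization and let $B$ be a bimodule over $\cC$. Consider the functors $F,F'\colon\cC\to\Fun(\cC\op,\Sp)$ given by $Fx=\Sigma^\infty_+\Map(-,x)$ and $F'x=B(-,x)$. By \eqref{eq:end} and the Yoneda lemma, $\int_\cC B\to\int_PB$ is the map $\map(F,F')\to\map(F\ell,F'\ell)$. It is an equivalence because $\ell$ is a localization. Hence $H_s(P;N)\cong H_s(\cC;N)$ by \eqref{eq:duality}.

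Every class in $H_s(P;N)$ comes from a finite subposet $P_0$. The poset $P_0$ embeds fully faithfully into the cube of its subsets, and the diagram $P_0\to\cC$ extends over this cube by left Kan extension.
\end{proof}

\section{Separated pairs of functors}\label{sec:separated}

In this section we construct the factorizations which will allow us to lower the dimension of a cube.

Let $\cE$ be an $\infty$-category, and let $\Lambda\colon\cE\op\to D(k)$ and $\Gamma\colon\cE\to D(k)$ be arbitrary functors. For a morphism $f$ we write $\Lambda/f$ and $\Gamma/f$ for the cofibers of $\Lambda(f)$ and $\Gamma(f)$. A factorization $X\xrightarrow{g}Y\xrightarrow{h}Z$ of $f$ induces cofiber sequences
\begin{equation}\label{eq:factor}
\Lambda/h\to\Lambda/f\to\Lambda/g\qquad\text{and}\qquad\Gamma/g\to\Gamma/f\to\Gamma/h.
\end{equation}

\begin{defn}
The pair $(\Lambda,\Gamma)$ is \textbf{separated} if for every morphism $f$, all integers $i,j$, and all classes $\lambda\in H_i(\Lambda/f)$ and $\gamma\in H_j(\Gamma/f)$ there is a factorization $f\simeq hg$ such that $\lambda$ dies in $\Lambda/g$ and $\gamma$ dies in $\Gamma/h$.
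\end{defn}

Either class alone is killed by a trivial factorization. The point is to kill both at once. Functors with values in $k$-modules are regarded as concentrated in degree zero.

\begin{lem}\label{lem:closure}
\begin{enumerate}
\item Separated pairs are closed under shifts and extensions in each variable, and hence under finite colimits in each variable.
\item If $(\Lambda,\Gamma)$ is separated, then so is $(H_i\Lambda,H_j\Gamma)$ for all $i,j$.
\end{enumerate}
\end{lem}
\begin{proof}
In (i) only the extensions need an argument. Let $\Gamma_1\to\Gamma\to\Gamma_2$ be a cofiber sequence such that both pairs $(\Lambda,\Gamma_i)$ are separated, and let $f,\lambda,\gamma$ be given. Choose $f\simeq hg$ such that $\lambda$ dies in $\Lambda/g$ and $\gamma$ dies in $\Gamma_2/h$. By \eqref{eq:factor}, $\lambda$ lifts to a class $\lambda'$ of $\Lambda/h$. Moreover, the image of $\gamma$ in $\Gamma/h$ lifts to a class $\gamma'$ of $\Gamma_1/h$. Now choose $h\simeq h'g'$ such that $\lambda'$ dies in $\Lambda/g'$ and $\gamma'$ dies in $\Gamma_1/h'$. Then $\lambda'$, and hence $\lambda$, lifts to $\Lambda/h'$. Thus $\lambda$ dies in $\Lambda/(g'g)$, while $\gamma$ dies in $\Gamma/h'$. Extensions in the first variable follow by passing to $\cE\op$, which exchanges the roles of the two functors.

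For (ii), the homology of $(H_i\Lambda)/f$ consists of the cokernel and the kernel of $H_i\Lambda(f)$. Naturally in $f$, the former is a submodule of $H_i(\Lambda/f)$ and the latter is a quotient of $H_{i+1}(\Lambda/f)$. So a class dies as soon as its image, respectively a chosen preimage, dies. The same applies to $\Gamma$.
\end{proof}

\begin{lem}\label{lem:diagram}
Let $\cC$ be a stable $\infty$-category or an abelian category, and let $(L,V)$ be a disjoint pair on $\Ho(\cC)$. For elements $a,b$ of a finite poset $Q$ the pair $(L\circ\ev_a,V\circ\ev_b)$ on $\Ho(\Fun(Q,\cC))$ is disjoint.
\end{lem}
\begin{proof}
The left adjoint $b_!$ of $\ev_b$ sends an object $D$ to the diagram with value $D$ at all $c\geq b$ and value zero elsewhere. Let $W$ be a diagram, $u\in L(W_a)$, and $v\in V(W_b)$. If $b\not\leq a$, then the counit $b_!W_b\to W$ kills $u$ and lifts $v$. If $b\leq a$, we choose $D\to W_b$ which kills the restriction of $u$ to $W_b$ and lifts $v$, and we take the adjoint map $b_!D\to W$.
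\end{proof}

\begin{prop}\label{prop:sep-stable}
Let $\cC$ be a stable $\infty$-category such that $\Ho(\cC)$ has square-zero dual. For $A,C\in\cC$ and elements $a,b$ of a finite poset $Q$, the pair $(L_A\circ\ev_a,V_C\circ\ev_b)$ on $\Fun(Q,\cC)$ is separated.
\end{prop}
\begin{proof}
Write $(L,V)$ for this pair, and let $f\colon X\to Z$ have cofiber $W$. By the long exact sequences, and naturally in $f$,
\begin{align*}
H_0(L/f)&\subseteq L(\Sigma^{-1}W),& L(W)&\twoheadrightarrow H_1(L/f),\\
H_0(V/f)&\subseteq V(W),& V(\Sigma^{-1}W)&\twoheadrightarrow H_1(V/f),
\end{align*}
and there is no other homology. So $\lambda$ and $\gamma$ are represented by elements $u\in L(\Sigma^iW)$ and $v\in V(\Sigma^jW)$ with $i,j\in\{0,-1\}$. The shifts can be absorbed into $A$ and $C$. By Lemmas~\ref{lem:elements} and~\ref{lem:diagram} there is hence a map $W'\to W$ which kills $u$ and lifts $v$. Put $Y=Z\times_WW'$. In the resulting factorization $X\to Y\to Z$ the first map has cofiber $W'$, where $u$ vanishes. The second one has cofiber $\cof(W'\to W)$, where $v$ vanishes.
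\end{proof}

For a pretriangulated category $\cT$ let $\cA=\fp\cT$ be the category of finitely presented additive functors from $\cT\op$ to abelian groups. We identify $\cT$ with the representable functors. The category $\cA$ is abelian, the objects of $\cT$ are projective and injective in it, and every object is both a quotient and a subobject of an object of $\cT$ \cite{Fre,Hel}. In particular, all $\Ext$-modules in $\cA$ are finitely generated over $k$.

\begin{prop}\label{prop:sep-abelian}
Let $\cT$ be pretriangulated with square-zero dual and let $\cA=\fp\cT$. For $A,C\in\cA$, an integer $q\geq0$, and elements $a,b$ of a finite poset $Q$, the pair
\[
\big(\Ext^q_\cA(A,\ev_a-)^\vee,\ \Ext^q_\cA(\ev_b-,C)^\vee\big)
\]
on $\Fun(Q,\cA)$ is separated.
\end{prop}
\begin{proof}
First let $A,C\in\cT$ and $q=0$. The functors $\Hom(A,-)^\vee$ and $\Hom(-,C)^\vee$ on $\cA$ are exact. They form a disjoint pair: given elements $u,v$ at $M\in\cA$, choose an epimorphism $W\to M$ with $W\in\cT$, restrict $u$ and lift $v$ to $W$, and apply Lemma~\ref{lem:elements}. By Lemma~\ref{lem:diagram} the pair $(L,V)$ in the statement is a disjoint pair of exact functors. Passing to images, we may take the morphisms $e$ in the definition of disjointness to be monomorphisms.

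For $f\colon X\to Z$ the homology of $L/f$ consists of $L(\ker f)$ and $L(\coker f)$, and similarly for $V$. For a factorization $f=hg$, the class $\lambda$ is restricted to $\ker g$ or $\coker g$, and $\gamma$ is pushed forward to $\ker h$ or $\coker h$. There are four cases.
\begin{enumerate}
\item If both classes live on $\ker f$, choose $W'\subseteq\ker f$ which kills $\lambda$ and lifts $\gamma$, and factor through $X/W'$.
\item If both live on $\coker f$, choose such a subobject $W'\subseteq\coker f$, and factor through its preimage in $Z$.
\item If $\lambda$ lives on $\ker f$ and $\gamma$ on $\coker f$, factor through $X\oplus Z$ by a monomorphism followed by an epimorphism.
\item If $\lambda$ lives on $\coker f$ and $\gamma$ on $\ker f$, factor through the image of $f$.
\end{enumerate}

In general, choose a projective resolution $A_\bullet\to A$ and an injective resolution $C\to C^\bullet$ by objects of $\cT$, and discard their terms of degree greater than $q+1$. The pair of complexes $\Hom(A_\bullet,\ev_a-)^\vee$ and $\Hom(\ev_b-,C^\bullet)^\vee$ is separated by the first part and Lemma~\ref{lem:closure}(i). We conclude by taking $H_q$ and using Lemma~\ref{lem:closure}(ii).
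\end{proof}

\section{The vanishing theorem}\label{sec:vanishing}

In this section we combine the previous two sections to show that higher cohomology vanishes.

\begin{prop}\label{prop:vanishing}
Let $\cC$ be a small $\infty$-category with finite colimits and let $N$ be a functor from $\cC\times\cC\op$ to $k$-modules. Suppose that the pair $(N(A,\ev_a-),N(\ev_b-,C))$ on $\Fun(Q,\cC)$ is separated for all $A,C\in\cC$, all finite posets $Q$, and all $a,b\in Q$. Then $H_s(\cC;N)=0$ for $s>0$.
\end{prop}
\begin{proof}
We show that a class which comes from a diagram of shape $Q\times[1]$ also comes from a diagram of shape $Q$. By Lemma~\ref{lem:cubes} and induction every class then comes from a single object, whose homology is concentrated in degree zero.

For $X,Y\in\Fun(Q,\cC)$ put
\[
\langle X,Y\rangle=\colim_{(a\leq b)\in\Tw(Q)\op}N(X_a,Y_b)\in D(k).
\]
This is covariant in $X$ and contravariant in $Y$. A diagram of shape $Q\times[1]$ is a morphism $f\colon X\to Z$ in $\Fun(Q,\cC)$. The functors $\Lambda=\langle X,-\rangle$ and $\Gamma=\langle-,Z\rangle$ are finite colimits of the functors in the hypothesis, so $(\Lambda,\Gamma)$ is separated by Lemma~\ref{lem:closure}.

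Consider any factorization $X\xrightarrow{g}Y\xrightarrow{h}Z$ of $f$ as a diagram $D\colon[2]\to\Fun(Q,\cC)$. For a non-empty subset $I\subseteq[2]$ we have
\[
C_I:=C(Q\times I;N)\simeq\colim_{(i\leq j)\in\Tw(I)\op}\langle D_i,D_j\rangle,
\]
since $\Tw$ preserves products. Thus $C_{ij}$ is the pushout of $C_i\leftarrow\langle D_i,D_j\rangle\to C_j$. The object $0\leq2$ can be omitted from $\Tw([2])\op$ by cofinality, because the remaining zigzag is contractible. Hence $C_{012}\simeq C_{01}\sqcup_{C_1}C_{12}$, and therefore
\begin{equation}\label{eq:split}
C_{012}/C_1\simeq C_{012}/C_{12}\oplus C_{012}/C_{01}.
\end{equation}

The quotient $C_{012}/C_{12}$ is the colimit of the diagram which takes the values
\[
\langle X,X\rangle\leftarrow\langle X,Y\rangle\leftarrow\langle X,Z\rangle
\]
at $0\leq0$, $0\leq1$, $0\leq2$ and vanishes elsewhere. This colimit is $\Lambda/g$. The restriction of the same diagram to $\Tw(\{0,2\})\op$ has colimit $C_{02}/C_2\simeq\Lambda/f$. So the map $C_{02}\to C_{012}/C_{12}$ is the composite of $C_{02}\to\Lambda/f$ with the map $\Lambda/f\to\Lambda/g$ from \eqref{eq:factor}. In the same way, $C_{02}\to C_{012}/C_{01}$ is the composite $C_{02}\to C_{02}/C_0\simeq\Gamma/f\to\Gamma/h$.

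Now let $z\in H_s(C_{02})$. Its images $\lambda\in H_s(\Lambda/f)$ and $\gamma\in H_s(\Gamma/f)$ do not depend on the factorization, and we choose one which kills them. By \eqref{eq:split} the image of $z$ in $H_s(C_{012})$ comes from $H_s(C_1)$. So its image in $H_s(\cC;N)$ comes from the diagram $Y\colon Q\to\cC$.
\end{proof}

\begin{thm}\label{thm:vanishing}
Let $\cT$ be pretriangulated with square-zero dual and let $s>0$.
\begin{enumerate}
\item If $\cC$ is a model of $\cT$ and $G,G'\colon\cT\to\cT'$ are adjointable, then
\[
H^s\big(\cC;\cT'(G-,G'-)\big)=0.
\]
\item If $\omega$ is a $k$-linear self-equivalence of $\cA=\fp\cT$, then for all $q\geq0$
\[
H^s\big(\cA;\Ext^q_\cA(-,\omega-)\big)=0.
\]
\end{enumerate}
\end{thm}
\begin{proof}
In both cases the bimodule $B$ has finitely generated values, so that $B\cong N^\vee$ for $N=B^\vee$. By \eqref{eq:duality} it suffices to verify the hypothesis of Proposition~\ref{prop:vanishing}. In (i), the adjunctions show that $N(A,-)$ and $N(-,C)$ are of the form $L_{A'}$ and $V_{C'}$, and Proposition~\ref{prop:sep-stable} applies. In (ii) we apply Proposition~\ref{prop:sep-abelian} to $\omega^{-1}A$ and $\omega C$.
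\end{proof}

\section{Lifting functors and transformations}\label{sec:lift}

In this section we use the first half of Theorem~\ref{thm:vanishing} to lift functors and natural transformations to models.

For a small additive $\infty$-category $\cB$, let $\cP(\cB)$ be the stable $\infty$-category of functors $\cB\op\to\Sp$ which preserve finite products. We denote its shifts by $[n]$. It has the pointwise $t$-structure, whose heart is the category of additive functors from $\Ho(\cB)\op$ to abelian groups. Its connective part is equivalent to the $\infty$-category of product-preserving presheaves of spaces \cite[\S C.1.5]{SAG}. In particular, there is a fully faithful Yoneda functor $y\colon\cB\to\cP(\cB)$ with connective values and with $\map(yX,M)\simeq M(X)$.

\begin{prop}\label{prop:lift}
Let $\cC$ be a small $\infty$-category, $\cD$ a small additive $\infty$-category, and $G\colon\Ho(\cC)\to\Ho(\cD)$ a functor. Let $B_n=\pi_n\Map_\cD(G-,G-)$, with the zero maps as base points. If $H^{n+2}(\cC;B_n)=0$ for all $n\geq1$, then there is a functor $\widetilde G\colon\cC\to\cD$ with $\Ho(\widetilde G)\cong G$.
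\end{prop}
\begin{proof}
The formula $\Pi_n(x)=\pi_ny(Gx)$ defines functors from $\cC$ to the heart of $\cP(\cD)$. We construct a tower of functors $G_n\colon\cC\to\cP(\cD)$ over $G_0=\Pi_0$, inducing isomorphisms on $\pi_0$, with the following property. For every $x$, the map $\varphi_x\colon y(Gx)\to G_n(x)$ classified by $\id\in[Gx,Gx]=\pi_0G_n(x)(Gx)$ is an $n$-truncation. By the Yoneda lemma the maps $\varphi_x$ are natural up to homotopy.

Given $G_{n-1}$, put $E(x,x')=\map(G_{n-1}(x),\Pi_n(x')[n+1])$. The cofiber of $\varphi_x\colon y(Gx)\to G_{n-1}(x)$ is $(n+1)$-connective. Restriction along $\varphi_x$ therefore shows that $\pi_{n+1}E\cong B_n$ and that $\pi_tE=0$ for all other $t\geq1$. The $k$-invariants of the objects $\tau_{\leq n}y(Gx)$ form a natural family of elements of the groups $\pi_0E(x,x)$. By Lemma~\ref{lem:edge}(i) and \eqref{eq:end} they are the components of a transformation $G_{n-1}\to\Pi_n[n+1]$. Its fiber $G_n$ has the required property.

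For $G_\infty=\lim_nG_n$ the maps $y(Gx)\to G_\infty(x)$ classified by the identities are equivalences. Hence $G_\infty\simeq y\widetilde G$ for some $\widetilde G$, and $\pi_0G_\infty\cong\Pi_0$ gives $\Ho(\widetilde G)\cong G$.
\end{proof}

\begin{thm}\label{thm:lift}
Let $\cC,\cD$ be small stable $\infty$-categories with Hom-finite homotopy categories, and let $\Ho(\cC)$ have square-zero dual.
\begin{enumerate}
\item Every adjointable functor $G\colon\Ho(\cC)\to\Ho(\cD)$ is isomorphic to $\Ho(\widetilde G)$ for an exact functor $\widetilde G\colon\cC\to\cD$. This functor is adjointable, and it is an equivalence if $G$ is one.
\item For any two such lifts, the map from $\pi_0\map(\widetilde G,\widetilde G')$ to the group of natural transformations $G\to G'$ is bijective. In particular, $\widetilde G$ is unique up to equivalence.
\end{enumerate}
\end{thm}
\begin{proof}
For every $t$ the bimodule $\pi_t\map(G-,G'-)=[\Sigma^tG-,G'-]$ has no cohomology in positive degrees by Theorem~\ref{thm:vanishing}(i). Thus (ii) follows from Lemma~\ref{lem:edge}(ii), and Proposition~\ref{prop:lift} provides a functor $\widetilde G$ which lifts $G$.

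We have to show that $\widetilde G$ is exact. It preserves zero objects. For $f\colon X\to Y$ in $\cC$, the universal property of pushouts hence gives a map from the cofiber sequence of $\widetilde Gf$ to the image of the cofiber sequence of $f$; compare \cite[\S8]{Gro16}. Its components are two identities, the comparison map $b\colon\cof(\widetilde Gf)\to\widetilde G\cof(f)$, and the comparison map $\Sigma\widetilde GX\to\widetilde G\Sigma X$. The last one is independent of $f$. With respect to the two cone systems in the proof of Theorem~\ref{thm:exact} it is therefore adapted to all $f$. By Proposition~\ref{prop:adapted} it equals $\psi_X$, and $b$ is invertible. So $\widetilde G$ preserves cofibers and is exact.

For an exact functor, a map $\widetilde Gc\to d$ which induces bijections $[x,c]\cong[\widetilde Gx,d]$ for all $x$ also induces equivalences of mapping spectra, as one sees by shifting $x$. Hence $\widetilde G$ has a right adjoint, and dually a left adjoint. The same argument shows that $\widetilde G$ is fully faithful if $G$ is.
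\end{proof}

\begin{warn}
Adjointability cannot be replaced by exactness. Let $p$ be odd and $\cC=\Perf\lS^\wedge_p$. Since $[\lS/p,\lS/p]=\lF_p$, there is an endofunctor
\[
X\mapsto\textstyle\bigoplus_nH_n(X;\lF_p)\otimes_{\lF_p}\Sigma^n\lS/p
\]
of $\Ho(\cC)$. It is exact, because every distinguished triangle of graded vector spaces is a sum of trivial ones. An exact lift would agree with $-\otimes\lS/p$ on maps between spheres. But the functor kills $\alpha_1\in\pi_{2p-3}\lS$, whereas $\alpha_1\otimes\lS/p\neq0$.
\end{warn}

\section{The construction of models}\label{sec:model}

In this section $\cT$ is a pretriangulated category with square-zero dual. We use the second half of Theorem~\ref{thm:vanishing} to build a model, one homotopy group of its mapping spaces at a time.

Let $\cA=\fp\cT$ and let $\omega$ be the exact self-equivalence of $\cA$ which extends $\Sigma^{-1}$. If $\cB$ is an additive $\infty$-category with $\Ho(\cB)\simeq\cT$, then there is an inclusion $\iota\colon\cA\to\cP(\cB)$ into the heart, which we often suppress. We write $\Ext^q_\cB(M,M')=[\iota M,\iota M'[q]]$. For $\cB=\cT$ these are the groups $\Ext^q_\cA(M,M')$.

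\begin{defn}
Let $1\leq n\leq\infty$. An \textbf{$n$-stage} is an additive $\infty$-category $\cB$ with an equivalence $\Ho(\cB)\simeq\cT$ and with the following properties.
\begin{enumerate}
\item[(S1)] The mapping spaces of $\cB$ are $n$-truncated.
\item[(S2)] There are maps $\theta_X\colon y(\omega X)[1]\to yX$, natural in $X\in\cT$ up to homotopy, which induce isomorphisms on $\pi_t$ for $1\leq t\leq n$.
\item[(S3)] For every morphism $f$ in $\cB$ the functor $\pi_0\fib(yf)$ is representable.
\end{enumerate}
The only \textbf{$0$-stage} is $\cT$ itself.
\end{defn}

In an $n$-stage, iterating $\theta$ gives natural isomorphisms $\pi_tyX\cong\omega^tX$ for $0\leq t\leq n$.

\begin{lem}\label{lem:fiber}
Let $f\colon Y\to Z$ be a morphism in an $n$-stage, $n\geq1$, let $F=\fib(yf)$, and let $yX\to F$ induce an isomorphism on $\pi_0$. Then it induces isomorphisms on $\pi_t$ for $0\leq t<n$, and an epimorphism on $\pi_n$ if $n$ is finite.
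\end{lem}
\begin{proof}
Precomposition with $\theta_A$ defines operations $\pi_tM(A)\to\pi_{t+1}M(\omega A)$. They are natural in $M\in\cP(\cB)$ and commute up to sign with connecting homomorphisms. For $0\leq t\leq n$ the elements of $\pi_t(yX)(A)$ are uniquely of the form $\theta^t\circ g$ with $g\colon A\to\omega^tX$, and the operation sends such an element to $\theta^{t+1}\circ\omega g$. So on representable objects the operation is bijective for $0\leq t<n$. By the five lemma, on $F$ it is bijective for $0\leq t<n-1$ and surjective for $t=n-1$. The claim follows by induction on $t$.
\end{proof}

\begin{con}\label{con:K}
We single out certain objects $K\in\cP(\cB)$ for an $n$-stage $\cB$ with $n$ finite. Each has only the two homotopy objects $\pi_0K=M$ and $\pi_{n+2}K\cong\omega^{n+1}M$ for some $M\in\cA$. It hence has a $k$-invariant in $\Ext^{n+3}_\cB(M,\omega^{n+1}M)$.

For $n=0$, let $\Sigma^{-1}Z\to X\to Y\xrightarrow{f}Z$ be a distinguished triangle. We let $K_f$ be the complex $X\to Y\to Z$ in degrees $2,1,0$. Here $M=\coker f$, and $\pi_2K_f\cong\coker(\omega f)=\omega M$ by the long exact sequence of the triangle.

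For $n\geq1$ and $X\in\cT$, we let $K_X=\cof(\theta_X)$. Here $M=X$, and $\pi_{n+2}K_X\cong\pi_ny(\omega X)\cong\omega^{n+1}X$.
\end{con}

\begin{prop}\label{prop:mu}
For every $n$-stage $\cB$ with $0\leq n<\infty$ there is a natural transformation $\mu\colon\iota\to\iota\omega^{n+1}[n+3]$ of functors $\cA\to\cP(\cB)$ such that each object $K$ from Construction~\ref{con:K} has $k$-invariant $\mu_{\pi_0K}$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:edge}(i) it suffices to establish two facts.
\begin{enumerate}
\item[(a)] The $k$-invariants belong to a natural family $\mu_M\in\Ext^{n+3}_\cB(M,\omega^{n+1}M)$, $M\in\cA$.
\item[(b)] We have $H^s(\cA;\Ext^q_\cB(-,\omega^{n+1}-))=0$ for $s\geq2$ and $q\leq n+2$.
\end{enumerate}

Let $n=0$. Then (b) is part of Theorem~\ref{thm:vanishing}(ii), and the family in (a) is Heller's. Indeed, every object of $\cA$ is a cokernel of a morphism in $\cT$. Every map $\alpha\colon\coker f\to\coker f'$ lifts to a commutative square and hence to a morphism of triangles. The resulting chain map $K_f\to K_{f'}$ induces $\alpha$ on $\pi_0$ and $\omega\alpha$ on $\pi_2$. So the $k$-invariants are well defined and natural.

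Let $n\geq1$ and let $M\in\cA$ be the cokernel of $f\colon Y\to Z$. With notation as in Lemma~\ref{lem:fiber}, put $K=\cof(yX[1]\to F[1])$. This object is built from the cells $yZ$, $yY[1]$, and $yX[2]$, so that $[K,M'[q]]=0$ for $M'\in\cA$ and $q\geq3$. By the lemma its only homotopy objects are $\pi_0K=M$ and $\pi_{n+2}K$. The cofiber sequence
\begin{equation}\label{eq:K}
K\to M\to(\pi_{n+2}K)[n+3]
\end{equation}
therefore shows that
\begin{equation}\label{eq:gap}
\Ext^q_\cB(M,M')=0\qquad\text{for }3\leq q\leq n+2,
\end{equation}
and that $\Ext^{n+3}_\cB(M,M')\cong\Hom(\pi_{n+2}K,M')$. If $M$ is representable, we can use $K=K_M$ and obtain an isomorphism
\[
\Ext^{n+3}_\cB(M,M')\cong\Hom(\omega^{n+1}M,M').
\]
It is natural in $M\in\cT$ and $M'\in\cA$, because $\theta$ is natural up to homotopy. Both sides are left exact in $M\in\cA$, the left one by \eqref{eq:gap} for $q=n+2$. So the isomorphism extends naturally to all $M\in\cA$. The identities of the objects $\omega^{n+1}M$ now give the family in (a).

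For (b) let $p\colon\cB\to\cT$ be the projection, and let $p_!\colon\cP(\cB)\to\cP(\cT)$ be left adjoint to restriction. Then $\Ext^q_\cB(M,M')=[p_!M,M'[q]]$. By \eqref{eq:K} the homotopy of $p_!M$ in degrees at most two is the homology of the complex $p_!K=(X\to Y\to Z)$. Thus $\pi_0p_!M=M$ and $\pi_1p_!M=0$. It follows that $\pi_2p_!$ is right exact on $\cA$. Using the objects $K_X$ we see that it agrees with $\omega$ on $\cT$, and hence $\pi_2p_!\cong\omega$. The truncation $p_!M\to M$ now yields $\Ext^q_\cB=\Ext^q_\cA$ for $q\leq1$, as well as a natural exact sequence
\[
0\to\Ext^2_\cA(M,M')\to\Ext^2_\cB(M,M')\to\Hom(\omega M,M')\to\Ext^3_\cA(M,M')\to0.
\]
The last map is surjective by \eqref{eq:gap} for $q=3$. Theorem~\ref{thm:vanishing}(ii) and the long exact cohomology sequences give (b) for $q\leq2$, and \eqref{eq:gap} covers the other values of $q$.
\end{proof}

\begin{con}\label{con:next}
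Let $\cB$ and $\mu$ be as in Proposition~\ref{prop:mu}, and write $\pi=\pi_0y\colon\cB\to\cA$. Composing the truncation $y\to\iota\pi$ with $\mu$ gives a transformation
\[
m\colon y\to H:=\iota\omega^{n+1}\pi[n+3]
\]
of additive functors $\cB\to\cP(\cB)$. Let $\cL$ be the $\infty$-category of pairs consisting of an object $X\in\cB$ and a map $yX\to HX$. The transformations $m$ and $0$ define two sections of $\cL\to\cB$. We let
\[
\cB'=\cB\times_\cL\cB
\]
be their pullback. The two projections to $\cB$ are equivalent, and we denote either one by $r\colon\cB'\to\cB$. By construction, the transformation $mr\colon yr\to Hr$ is null.

The space $\Map(yX,HX')$ is an Eilenberg--Mac Lane space with homotopy group $\cT(X,\omega^{n+1}X')$ in degree $n+3$. Since it is connected, $r$ is essentially surjective. Mapping spaces in $\cL$ are equalizers of two maps $\Map_\cB(X,X')\to\Map(yX,HX')$. So on mapping spaces the fibers of $\cL\to\cB$ have this homotopy group in degree $n+2$, and those of $r$ have it in degree $n+1$. Hence $\Ho(\cB')\simeq\cT$. All the functors involved preserve finite products and coproducts, and so $\cB'$ is additive.

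Let $y'$ be the Yoneda functor of $\cB'$, and let $(r_!,r^\ast)$ be the induced adjunction between $\cP(\cB')$ and $\cP(\cB)$. We have shown that $y'X$ is $(n+1)$-truncated, that the unit $y'X\to r^\ast yX$ is the $n$-truncation, and that there is a natural isomorphism
\begin{equation}\label{eq:top}
\pi_{n+1}y'X\cong\omega^{n+1}X.
\end{equation}
\end{con}

\begin{prop}\label{prop:next}
The $\infty$-category $\cB'$ is an $(n+1)$-stage.
\end{prop}
\begin{proof}
We begin with two observations. First, $r^\ast\mu$ is null. Indeed, every connective object of $\cP(\cB')$ is the colimit of the representables over it, and for $M\in\cA$ we have $\Map(y'X,r^\ast\iota M)=\Hom(\pi rX,M)$. So $r^\ast\iota$ is the left Kan extension of $y'$ along $\pi r$. For every functor $\Theta\colon\cA\to\cP(\cB)$ this gives
\[
\map(r^\ast\iota,r^\ast\Theta)\simeq\map(y',r^\ast\Theta\pi r)\simeq\map(yr,\Theta\pi r).
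\]
For $\Theta=\iota\omega^{n+1}[n+3]$ these equivalences take $r^\ast\mu$ to $mr$, which is null. Consequently, for each $K$ from Construction~\ref{con:K} there is a map
\[
\rho\colon r^\ast K\to(\pi_{n+2}K)[n+2]
\]
which induces the identity on $\pi_{n+2}$.

Second, let $\Phi$ be the cofiber of the unit $\id\to r^\ast r_!$. This is an exact functor, and $\Phi(y'X)\simeq\omega^{n+1}X[n+2]$ by \eqref{eq:top}. If $K'$ is built from finitely many non-negative shifts of representables, it follows that $\Phi K'$ is $(n+2)$-connective and that $\pi_{n+2}\Phi K'\cong\omega^{n+1}\pi_0K'$.

Property (S1) has already been established. Let $n\geq1$. Then (S3) is inherited from $\cB$, and the maps $\theta_X$ lift uniquely to maps $\theta'_X$ for $\cB'$. It remains to show that $\pi_{n+1}\theta'_X$ is invertible. Put $K'=\cof(\theta'_X)$, so that $r_!K'=K_X$. The restriction of $\rho$ to $K'$ is null, since $K'$ has cells only in dimensions $0$ and $2<n+2$. Hence $\rho$ factors through $\Phi K'$, and $\pi_{n+2}K_X\to\pi_{n+2}\Phi K'$ is a split monomorphism. Its source and target are both isomorphic to $\omega^{n+1}X$. The endomorphism ring of this object is finitely generated over $k$, so one-sided inverses in it are two-sided, and the map is invertible. Since $\pi_{n+1}K_X=0$, the long exact sequence gives $\pi_{n+1}K'=0$. Thus $\pi_{n+1}\theta'_X$ is an epimorphism between two copies of the projective object $\omega^{n+1}X$. It is invertible for the same reason.

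Let $n=0$. By the Yoneda lemma, \eqref{eq:top} defines maps $\theta_X$ as in (S2). For (S3) let $f\colon Y\to Z$ have cokernel $M$, and put $C=\cof(y'f)$. We have to show that $\pi_1C$ is representable. Let $X\to Y\to Z$ be as in Construction~\ref{con:K}. A nullhomotopy of this composite in $\cB'$ gives a map $y'X[1]\to C$, whose cofiber $K'$ satisfies $r_!K'\simeq K_f$. Let $D$ be the cofiber of $C\to K'\to r^\ast K_f$.

We compute $\pi_2D$ in two ways. There is a cofiber sequence $y'X[2]\to D\to\Phi K'$, and hence an exact sequence $X\to\pi_2D\to\omega M\to0$. The projection of $K_f$ to its top cell induces a map $D\to X[2]$ which splits the first map. So $\pi_2D\cong X\oplus\omega M$. On the other hand, $\pi_1K_f=0$ gives an exact sequence
\[
\omega M=\pi_2K_f\to\pi_2D\to\pi_1C\to0.
\]
The restriction of $\rho$ to $C$ is null, since $C$ has cells in dimensions $0$ and $1$. So $\rho$ factors through $D$ and splits the first map of this sequence. Altogether,
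\[
\pi_1C\oplus\omega M\cong X\oplus\omega M.
\]
The endomorphism rings in $\cA$ are finitely generated modules over the complete local ring $k$, and so the Krull--Schmidt theorem holds in $\cA$. We conclude that $\pi_1C\cong X$.
\end{proof}

\begin{thm}\label{thm:model}
Every pretriangulated category with square-zero dual has a model.
\end{thm}
\begin{proof}
Starting from $\cB_0=\cT$, Construction~\ref{con:next} and Proposition~\ref{prop:next} give a tower of $n$-stages $\cB_n$. Each functor $\cB_{n+1}\to\cB_n$ is essentially surjective and is the $n$-truncation on mapping spaces. The limit $\cC$ is therefore an $\infty$-stage. By Lemma~\ref{lem:fiber}, for every morphism $f$ in $\cC$ the connective cover of $\fib(yf)$ is representable. In other words, $f$ has a fiber. Being additive, $\cC$ then has all finite limits.

By (S2) the loop functor $\Omega$ of $\cC$ induces the equivalence $\omega$ on $\Ho(\cC)$. As $\Omega$ preserves finite limits and $\pi_t\Map(X,Y)\cong[X,\Omega^tY]$, it is an equivalence. Hence $\cC$ is stable \cite[Cor.~1.4.2.27]{HA}. Its suspension induces the $k$-linear functor $\omega^{-1}$ on $\cT$. By Theorem~\ref{thm:exact} the equivalence $\Ho(\cC)\simeq\cT$ has an exact structure.
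\end{proof}

\section{The canonicity of models}\label{sec:main}

In this section we put the results together. We begin with a consequence for an arbitrary $k$ and then specialize to $k=\lZ_p$, where linear structures can be ignored.

\begin{cor}
A pretriangulated category with square-zero dual satisfies the octahedral axiom and has a model which is unique up to equivalence. In particular, its triangulation is the canonical triangulation of a strong stable derivator defined on homotopy finite categories.
\end{cor}
\begin{proof}
Combine Theorems~\ref{thm:model} and~\ref{thm:lift}. The derivator is $J\mapsto\Ho(\Fun(J,\cC))$ for a model $\cC$.
\end{proof}

Let $\mathfrak{C}_p$ be the following $2$-category. Its objects are the ordinary categories which are Hom-finite over $\lZ_p$, have square-zero dual, and admit a pretriangulation. All three conditions are properties. Its morphisms are the adjointable functors, and its $2$-cells are all natural transformations. Let $\mathfrak{S}_p$ be the $2$-category of small stable $\infty$-categories with homotopy category in $\mathfrak{C}_p$, adjointable functors, and homotopy classes of natural transformations.

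\begin{thm}\label{thm:main}
The $2$-functor $\Ho\colon\mathfrak{S}_p\to\mathfrak{C}_p$ is a biequivalence.
\end{thm}
\begin{proof}
It is surjective on objects up to equivalence by Theorem~\ref{thm:model}. Adjointable functors of stable $\infty$-categories are exact, and so it induces equivalences of morphism categories by Theorem~\ref{thm:lift}.
\end{proof}

For the remaining two statements let $R$ be a ring spectrum as in Proposition~\ref{prop:criterion}, for instance one of those in Examples~\ref{egs:rings}.

\begin{cor}\label{cor:rigid}
Let $\cK$ be a presentable stable $\infty$-category. If $\Ho(\cK)$ and $\Ho(\Mod R)$ are equivalent as categories, then $\cK\simeq\Mod R$. The latter equivalence can be chosen to induce the given one on compact objects.
\end{cor}
\begin{proof}
Compactness is expressed in terms of coproducts in the homotopy category, and compact generation means that every non-zero object receives a non-zero map from a compact one \cite[\S1.4.4]{HA}. Both notions are preserved by equivalences of categories. So $\cK$ is the Ind-completion of its subcategory $\cK^c$ of compact objects, and $\Ho(\cK^c)\simeq\Ho(\Perf R)$. Now apply Theorem~\ref{thm:lift} and pass to Ind-completions.
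\end{proof}

\begin{cor}\label{cor:kernels}
Let $R'$ be a ring spectrum whose homotopy groups are finitely generated $\lZ_p$-modules.
\begin{enumerate}
\item Every adjointable functor $\Ho(\Perf R)\to\Ho(\Perf R')$ is isomorphic to $-\otimes_RM$ for an $R$-$R'$-bimodule $M$, and $M$ is unique up to equivalence.
\item The isomorphism classes of self-equivalences of the category $\Ho(\Perf R)$ correspond bijectively to the equivalence classes of invertible $R$-bimodules.
\item For all $t\in\lZ$, the group of natural transformations $\Sigma^t\to\id$ on $\Ho(\Perf R)$ is the topological Hochschild cohomology group $\pi_t\map_{R\otimes R\op}(R,R)$.
\end{enumerate}
\end{cor}
\begin{proof}
The $\infty$-category of exact functors $\Perf R\to\Perf R'$ is equivalent to that of $R$-$R'$-bimodules which are perfect over $R'$ \cite[\S4.8.4]{HA}. The claims thus follow from Theorem~\ref{thm:lift}.
\end{proof}

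\begin{rmk}
The hypotheses limit the scope of these results in three ways. Completeness of $k$ is used for the limit in Proposition~\ref{prop:adapted}, for the duality in Theorem~\ref{thm:vanishing}, and for the cancellation in Proposition~\ref{prop:next}, and we make no claim about integral categories. The models are stable $\infty$-categories, and we do not assert that they are $k$-linear. Finally, Corollary~\ref{cor:rigid} identifies the given equivalence only on compact objects.
\end{rmk}

\end{document}
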